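\documentclass[11pt,oneside]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Alex}{\operatorname{Alex}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Short closed geodesics with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact Alexandrov space without boundary has a closed quasigeodesic whose length is bounded in terms of the dimension, the diameter and the lower curvature bound, with no assumption on the volume. In particular, a closed $n$-manifold of nonnegative sectional curvature has a closed geodesic of length at most $C(n)$ times its diameter. The proof rests on a Lipschitz compression theorem whose constants are unaffected by collapse.
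\end{abstract}

\maketitle
\pagestyle{headings}
\tableofcontents

\section*{Introduction}

Let $\Alex^n(\kappa)$, $n\ge1$, be the class of complete $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$. By the globalization theorem \cite{BGP}, the curvature bound need only be checked in small domains. Petrunin \cite{Pet16} and Li \cite{Li} extended this to certain incomplete spaces, in which those domains have no uniform size. This paper treats another passage from local to global in which a uniform size is missing. Small balls in an Alexandrov space can be contracted in a Lipschitz way, but how small they must be depends on the space. We replace these local contractions by a global structure with uniform constants, and use it to find short closed geodesics.

We follow the definitions in \cite{Pet07}. A locally Lipschitz function $f$ on an open subset of $X\in\Alex^n(\kappa)$ is $\lambda$-\emph{concave} if $(f\circ\gamma)''\le\lambda$ along unit speed geodesics. When $\partial X\ne\varnothing$, this is required of the lift of $f$ to the double of $X$. A \emph{quasigeodesic} is a unit speed curve $\gamma$ such that $(f\circ\gamma)''\le\lambda$ for every $\lambda$ and every $\lambda$-concave $f$, wherever the composition is defined. It is \emph{closed of length} $\ell>0$ if it is defined on $\mathbb R$ and is $\ell$-periodic. In a Riemannian manifold without boundary, quasigeodesics are the usual geodesics. A closed set $E\subset X$ is \emph{extremal} \cite{PP} if it is preserved by the gradient flows of all semiconcave functions. Examples are $X$ itself and the components of $\partial X$.

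Every closed Riemannian manifold has a closed geodesic \cite{LF}. Gromov \cite{Gr83} asked whether the shortest one has length at most $c(n)\operatorname{vol}^{1/n}$, and the analogous question for the diameter is equally well known. The following results are the closest to ours.
\begin{itemize}
  \item Every closed convex surface has a closed quasigeodesic (Pogorelov \cite{Po}).
  \item Both bounds hold for Riemannian $2$-spheres (Croke \cite{Cr}) and for convex hypersurfaces in Euclidean space (Treibergs \cite{Tr}, Croke \cite{Cr}).
  \item If $\sec\ge-1$, $\diam\le D$ and $\operatorname{vol}\ge v>0$, there is a closed geodesic of length at most $C(n,D,v)$ (Nabutovsky and Rotman \cite{NR03}, following \cite{Ro00}).
  \item If $\operatorname{Ric}\ge n-1$, there is a closed geodesic of length at most $8\pi n$ (Rotman \cite{Ro24}).
\end{itemize}
Our first theorem removes the volume bound from the result of Nabutovsky and Rotman. It also extends the existence theorem to singular spaces of every dimension.

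\begin{thmA}
  There is $C=C(n,D)$ with the following property. Let $X\in\Alex^n(-1)$ with $\diam X\le D$, and let $E\subset X$ be a connected extremal subset which is not contractible. Then $E$ contains a closed quasigeodesic of $X$ of length at most $C\cdot\diam X$.
\end{thmA}

\begin{cor}\label{cor.main}
  Let $X\in\Alex^n(-1)$ with $\diam X\le D$.
  \begin{enumerate}
    \item If $\partial X=\varnothing$, then $X$ has a closed quasigeodesic of length at most $C(n,D)\diam X$. In particular, a closed Riemannian $n$-manifold $M$ with $\sec\ge0$ has a closed geodesic of length at most $C(n)\diam M$.
    \item If $\partial X\ne\varnothing$ and $n\ge2$, then there is such a closed quasigeodesic lying in $\partial X$.
  \end{enumerate}
\end{cor}

To our knowledge, the estimate in (1) is new for Riemannian manifolds, and the existence statement is new for Alexandrov spaces of general dimension. Part (2) is related to the conjecture, recalled in \cite{Li}, that convex hypersurfaces in an Alexandrov space inherit its lower curvature bound; see \cite{AKP,Le,LV} for the Riemannian, smoothable and polyhedral cases. Our proof does not use that conjecture.

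To state the main tool, define a \emph{push} of a set $A\subset X$, of \emph{duration} $T$, to be a homotopy $h_t\colon A\to X$, $0\le t\le T$, such that $h_0$ is the inclusion,
$$|h_t(x)\,h_t(y)|\le2|xy|,\qquad |h_s(x)\,h_t(x)|\le|s-t|,$$
and $h_t(A\cap E)\subset E$ for every extremal subset $E$. It pushes $A$ \emph{into} $B$ if $h_T(A)\subset B$.

\begin{thmB}
  There is $N=N(n,D)$ with the following property. For any $X\in\Alex^n(-1)$, $p\in X$ and $0<r\le D$, there are at most $N$ closed balls $\bar B(x_\alpha,r_\alpha)$, $r_\alpha\ge0$, such that every nonempty set $A\subset\bar B(p,r)$ has a push of duration at most $r$ into one of these balls with
  $$r_\alpha\le N\cdot\diam A.$$
\end{thmB}

Thus a single list of $N$ balls serves for sets of all sizes. Our constants are very large, and we do not answer the following questions.
\begin{itemize}
  \item {\it For manifolds with $\sec\ge0$, can $\diam M$ be replaced by $(\operatorname{vol}M)^{1/n}$?}
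  \item {\it Does the Riemannian case of Theorem A hold with a lower Ricci curvature bound?}
\end{itemize}

The difficulty in a collapsed space is that a very short loop may have to travel far before it can be contracted, and this can happen at any scale. The proof has four steps. Section 1 proves Theorem B. Section 2 shows that families of loops can be shortened until a closed quasigeodesic is met. Section 3 combines the two: if there are no short closed quasigeodesics, then loops of bounded length contract through loops of bounded length with the base point fixed. Section 4 turns this into a short sweepout and proves Theorem A. Examples are collected in Section 5.

Several ideas come from earlier work. The alternation of compressing and covering in Section 1 is Gromov's \cite{Gr81}; versions for Alexandrov spaces and extremal subsets are in \cite{Ya,Fu}. Gradient flows were used to obtain uniformly Lipschitz homotopies of collapsed manifolds in \cite{KPT}. What we add is a way to compress through arbitrarily many scales with a bounded Lipschitz constant. The deformation in Section 2 is modeled on Petrunin's proof of the generalized Liberman lemma \cite[\S2.3]{Pet07}. Shortening a homotopy by means of a finite net of loops goes back to \cite{Ro00,NR03}, and the principle behind Section 4 is due to Nabutovsky and Rotman \cite{NR13}.

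\bigskip
\begin{center}{\bf Notation and conventions}\end{center}
\begin{itemize}
  \item $|xy|$ -- the distance in $X$.
  \smallskip
  \item $B(x,r)$, $\bar B(x,r)$ -- the open and the closed ball; $\bar B(x,0)=\{x\}$.
  \smallskip
  \item $\uparrow_x^y$ -- the direction at $x$ of a shortest path from $x$ to $y$.
  \smallskip
  \item $\tilde\measuredangle(x\,_z^y)$ -- the comparison angle at $x$ in the plane of curvature $-1$.
  \smallskip
  \item $d_E$ -- the intrinsic metric of $E$.
  \smallskip
  \item $|\gamma'|$ -- the metric speed of an absolutely continuous curve.
  \smallskip
  \item $C_1,C_2,\dots$ -- constants depending only on $n$ and $D$. We always take $D\ge1$.
\end{itemize}

\section{Lipschitz compression}

In this section $X\in\Alex^n(-1)$. On a set where $|q\,\cdot|\ge R>0$, the function $|q\,\cdot|$ is $\coth R$-concave, hence $(1+1/R)$-concave. We first recall the properties of gradient flows that we need.

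\begin{lem}[{\cite[1.3.3, 2.1.2, 2.1.4, 2.2.1]{Pet07}}]\label{flow}
  Let $f$ be a $\lambda$-concave $L$-Lipschitz function on an open set $\Omega\subset X$, and let $\Phi^t$ be its gradient flow. Its trajectories have right velocity $\nabla f$ and speed at most $L$. As long as the trajectories and shortest paths involved stay in $\Omega$, the following hold.
  \begin{enumerate}
    \item $\displaystyle\langle\uparrow_y^z,\nabla_yf\rangle\ge\frac{f(z)-f(y)}{|yz|}-\frac\lambda2|yz|$.
    \item $|\Phi^t(x)\,\Phi^t(y)|\le e^{\lambda t}|xy|$.
    \item If $\gamma$ is absolutely continuous and $\tau\ge0$ is smooth, then $\gamma_1(t)=\Phi^{\tau(t)}(\gamma(t))$ is absolutely continuous, and almost everywhere
    $$|\gamma_1'|^2\le e^{2\lambda\tau}\left(|\gamma'|^2+2\tau'(f\circ\gamma)'+L^2\tau'^2\right).$$
  \end{enumerate}
\end{lem}

Part (3) is the infinitesimal form of the two-point estimate \cite[2.1.4(iii)]{Pet07}, so it holds in any absolutely continuous parametrization.

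\begin{lem}\label{sink}
  Let $z\in X$, $0\le a<b$ and $0<\lambda\le1/(2b)$. Let $Q\ne\varnothing$ be a finite set such that $|q\,\cdot|$ is $\lambda$-concave on $B(z,3b)$ for each $q\in Q$. Suppose that for every $y$ with $a\le|zy|\le b$ there is $q\in Q$ with
  \begin{equation}\label{toward}
    |qy|\le|qz|-\tfrac12|zy|.
  \end{equation}
  Then the gradient flow $\Phi^t$ of the $1$-Lipschitz function $f=\min_{q\in Q}(|q\,\cdot|-|qz|)$ preserves $\bar B(z,b)$ and is $e^{\lambda t}$-Lipschitz there. Moreover, $\Phi^{4b}(\bar B(z,b))\subset\bar B(z,a)$.
\end{lem}

\begin{proof}
  The function $f$ is $\lambda$-concave on $B(z,3b)$ and $f(z)=0$. If $y\ne z$ and $a\le|zy|\le b$, then $f(y)\le-|zy|/2$, and Lemma \ref{flow}(1) gives
  $$\langle\uparrow_y^z,\nabla_yf\rangle\ge\tfrac12-\tfrac12\lambda b\ge\tfrac14.$$
  So at such points the distance from a trajectory to $z$ has right derivative at most $-1/4$. Hence both $\bar B(z,b)$ and $\bar B(z,a)$ are preserved, and the first is carried into the second by time $4b$. Shortest paths between points of $\bar B(z,b)$ lie in $B(z,3b)$, so Lemma \ref{flow}(2) applies.
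\end{proof}

\begin{cor}\label{local}
  For every $p\in X$ and all sufficiently small $\delta>0$, the ball $\bar B(p,\delta)$ has a push of duration $4\delta$ into $\{p\}$.
\end{cor}

\begin{proof}
  Choose a finite set $Q\not\ni p$ whose directions $\uparrow_p^q$ form a $\frac\pi4$-net in the space of directions at $p$. The functions $|q\,\cdot|$ are $\lambda$-concave near $p$ for some $\lambda>0$. Thus for each $y$ near $p$ there is $q\in Q$ with
  $$|qy|\le|qp|-|py|\cos\tfrac\pi4+\tfrac\lambda2|py|^2\le|qp|-\tfrac12|py|.$$
  Apply Lemma \ref{sink} with $a=0$ and $b=\delta$, where $\delta$ is so small that $e^{4\lambda\delta}\le2$.
\end{proof}

We now make this argument uniform. There is $m_0=m_0(n)$ such that any space of directions of $X$ contains at most $m_0$ directions with pairwise angles $\ge1/3$ (see \cite{BGP}). Fix $\eta=\eta(n,D)>0$ with
\begin{equation}\label{eta}
  \eta\le\frac1{600D},\qquad e^{80D\eta m_0}\le2.
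\end{equation}
A finite set $Q$ is a \emph{frame} for $\bar B(x,r)$, $r>0$, if for every $w\in B(x,10r)$:
\begin{enumerate}
  \item[(F1)] $|qw|\ge r/(4\eta)$ for all $q\in Q$;
  \item[(F2)] $\tilde\measuredangle(w\,_{q'}^q)\ge1/3$ for all distinct $q,q'\in Q$.
\end{enumerate}
By Toponogov comparison, a frame has at most $m_0$ points. A ball $\bar B(x,r)$, $r>0$, is $Q$-\emph{compressible} if it contains a point $z$ such that every $y$ with $r/2\le|zy|\le2r$ satisfies (\ref{toward}) for some $q\in Q$. Otherwise it is $Q$-\emph{incompressible}.

\begin{lem}\label{compress}
  Let $Q\ne\varnothing$ be a frame for $B=\bar B(x,r)$, where $r\le\eta D$. Then $B$ has a push of duration at most $16r$, by $e^{80D\eta}$-Lipschitz maps, into a ball $B'=\bar B(x',r')$ such that $r'\le r$, $|xx'|+r'\le2r$, and either $r'=0$ or $B'$ is $Q$-incompressible.
\end{lem}

\begin{proof}
  By (F1), the functions $|q\,\cdot|$, $q\in Q$, are $\lambda$-concave on $B(x,10r)$ with $\lambda=1+4\eta/r$. Note that $\lambda r\le5D\eta\le1/120$.

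  Put $x_0=x$ and $r_k=2^{-k}r$. If $\bar B(x_k,r_k)$ is $Q$-compressible, let $x_{k+1}$ be the point $z$ from the definition. Then $|xx_k|\le2r-2r_k$, and
  $$\bar B(x_k,r_k)\subset\bar B(x_{k+1},2r_k),\qquad B(x_{k+1},6r_k)\subset B(x,10r).$$
  Lemma \ref{sink}, with $a=r_k/2$ and $b=2r_k$, carries $\bar B(x_k,r_k)$ into $\bar B(x_{k+1},r_{k+1})$ in time $8r_k$. We stop at the first incompressible ball. If there is none, then $x_k$ converges to a point $x'$. Since the trajectories have speed at most $1$, the homotopy extends to its final time, and we put $r'=0$.

  The total time is at most $16r$. The same $\lambda$ is used at every step, so the Lipschitz constant is at most $e^{16\lambda r}\le e^{80D\eta}$.
\end{proof}

When the compression stops, the frame can be enlarged.

\begin{lem}\label{enlarge}
  Let $Q$ and $B'=\bar B(x',r')$ be as in Lemma \ref{compress}, with $r'>0$. For every $z\in B'$ there is $y\notin Q$ such that $Q\cup\{y\}$ is a frame for $\bar B(z,\eta r')$.
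\end{lem}

\begin{proof}
  As $B'$ is incompressible, there is $y$ with $r'/2\le|zy|\le2r'$ and
  \begin{equation}\label{away}
    |qy|>|qz|-\tfrac12|zy|\quad\text{for all }q\in Q.
  \end{equation}
  Let $w\in B(z,10\eta r')$. Then $w\in B(x,10r)$, so (F1) and (F2) continue to hold for the points of $Q$. Put $b=|wy|$. We have $r'/4\le b\le3r'\le1$, and the first inequality is (F1) for $y$.

  Let $q\in Q$, $a=|wq|$ and $\theta=\tilde\measuredangle(w\,_y^q)$. Then $a\ge r/(4\eta)>b$, so $y\ne q$. By (\ref{away}) and (\ref{eta}),
  $$|qy|>a-\tfrac12b-15\eta r'\ge a-\tfrac35b.$$
  In the comparison triangle, the vertices corresponding to $q$ and $y$ are joined by a radial segment followed by a circular arc of radius $b$. Hence
  $$|qy|\le a-b+\theta\sinh b\le a-b+\tfrac65\theta b.$$
  These two inequalities give $\theta\ge1/3$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem B}]
  We may assume $r\le\diam X$. We construct a finite tree of balls, with root $\bar B(p,r)$ in generation $0$.

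  A ball of radius $0$ has no children. Given a ball $B'$ of radius $r'>0$ in generation $j$, choose a maximal $\frac12\eta r'$-separated set of points $z\in B'$. By Bishop--Gromov comparison, their number is bounded in terms of $n$ and $D$. Each ball $\bar B(z,\eta r')$ has a frame with $j+1$ points. For $j=0$, take one point at distance $r/2$ from $z$. For $j\ge1$, use Lemma \ref{enlarge}. Apply Lemma \ref{compress} to each of these framed balls. The resulting balls are the children of $B'$.

  A frame has at most $m_0$ points, so there is no generation after the $m_0$-th. The number of balls in the tree is therefore bounded in terms of $n$ and $D$. These are the balls $\bar B(x_\alpha,r_\alpha)$.

  Now let $A\subset\bar B(p,r)$. Suppose that $A$ has been pushed into a ball $B'$ of the tree, of radius $r'$. Its image has diameter at most $2\diam A$. If $r'>0$ and $2\diam A\le\eta r'/2$, then the image lies in one of the balls $\bar B(z,\eta r')$, and we push it on into the corresponding child. Otherwise we stop, and in that case $r'\le(4/\eta)\diam A$.

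  At most $m_0$ pushes are composed, so by (\ref{eta}) the Lipschitz constant never exceeds $2$. The total duration is at most $16r(\eta+\eta^2+\cdots)\le r$. Extremal subsets are preserved because only gradient flows and their limits are used.
\end{proof}

\begin{cor}\label{intrinsic}
  Let $\diam X\le D$, and let $E\subset X$ be a connected extremal subset.
  \begin{enumerate}
    \item The metric $d_E$ is finite and geodesic, and it induces the given topology of $E$.
    \item For each $k\ge1$ there is $M_k=M_k(n,D)$ such that, for all $x\in X$ and $\rho>0$, the set $E\cap\bar B(x,k\rho)$ is covered by at most $M_k$ closed $d_E$-balls of radius $\rho$.
    \item Every connected subset of $E\cap\bar B(x,\rho)$ has $d_E$-diameter at most $2M_1\rho$.
    \item The space $E$ is an ANR. Sufficiently close maps into $E$ are homotopic, and every continuous map from a sphere to $E$ is homotopic to a Lipschitz map.
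  \end{enumerate}
\end{cor}

\begin{proof}
  By Corollary \ref{local}, $d_E(p,y)\le4|py|$ for all $y\in E$ close to a given $p\in E$. As $E$ is compact and connected, (1) follows.

  For (2), cover $\bar B(x,k\rho)$ by a bounded number of balls of radius $\min\{\rho,D\}$. In each of them apply Theorem B to one-point sets. It joins every point of $E$ in that ball to one of at most $N$ points, by a curve in $E$ of length at most $\rho$. Part (3) follows from (2).

  By Corollary \ref{local}, for $p\in E$ and small $\delta$ the set $E\cap\bar B(p,\delta)$ has a Lipschitz contraction inside $E\cap\bar B(p,5\delta)$. So $E$ is a finite-dimensional locally contractible compact metric space, and hence an ANR. In particular, close maps are homotopic. A Lipschitz approximation of a continuous map is built over the skeleta of a fine triangulation, using these contractions to fill in the simplices.
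\end{proof}

\section{Shortening families of closed curves}

From now on $X\in\Alex^n(-1)$, $\diam X\le D$, and $E\subset X$ is a connected extremal subset. The energy of a curve is only lower semicontinuous in the uniform topology. To obtain a continuous functional, we carry an upper bound for the energy density along with the curve.

Let $\mathbb S=\mathbb R/\mathbb Z$. Let $\cZ$ be the set of pairs $z=(\gamma,\mu)$, where $\gamma\colon\mathbb S\to E$ is absolutely continuous and $\mu$ is a finite Borel measure on $\mathbb S$ with $\mu\ge|\gamma'|^2dt$. An equivalent condition on the pair is
\begin{equation}\label{holder}
  |\gamma(s)\gamma(t)|^2\le(t-s)\,\mu([s,t])\qquad\text{for }0<t-s<1.
\end{equation}
We use uniform convergence for $\gamma$ and weak convergence for $\mu$. Then $\cE(z)=\mu(\mathbb S)$ is continuous, and $\gamma$ has length at most $\sqrt{\cE(z)}$. Condition (\ref{holder}) is closed, so by the Arzel\`a--Ascoli theorem $\cZ^b=\{\cE\le b\}$ is compact and metrizable.

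We use two kinds of \emph{moves} $z\mapsto z_s=(\gamma_s,\mu_s)$, defined for small $s\ge0$.

\smallskip
(I) For a smooth function $\xi$ on $\mathbb S$, put $\phi_s(t)=t+s\xi(t)$ and
$$\gamma_s=\gamma\circ\phi_s^{-1},\qquad\mu_s=(\phi_s)_*(\mu/\phi_s').$$
The \emph{slope} of this move is $\sigma(z)=-\int\xi'\,d\mu$.

\smallskip
(II) Let $f$, $\Omega$ and $\Phi$ be as in Lemma \ref{flow}, and let $\tau\ge0$ be a smooth function on $\mathbb S$. Near any pair with $\gamma(\supp\tau)\subset\Omega$, put
$$\gamma_s(t)=\Phi^{s\tau(t)}(\gamma(t)),\qquad
\mu_s=e^{2\lambda s\tau}\Big(\mu+\big(2s\tau'(f\circ\gamma)'+s^2L^2\tau'^2\big)dt\Big),$$
with no change outside $\supp\tau$. By Lemma \ref{flow}(3) and the extremality of $E$, we have $z_s\in\cZ$. The slope of this move is
$$\sigma(z)=2\lambda\int\tau\,d\mu-2\int\tau''\,(f\circ\gamma)\,dt.$$

In both cases $\sigma$ is continuous, and $z_s$ is jointly continuous in $(z,s)$. For (II), this is seen by testing $\mu_s$ against smooth functions and integrating by parts. Also
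\begin{equation}\label{slope}
  \cE(z_s)=\cE(z)+s\,\sigma(z)+O(s^2),
\end{equation}
locally uniformly in $z$. Call $z$ \emph{critical} if every move defined at $z$ has $\sigma(z)\ge0$.

To identify the critical pairs we need the following function.

\begin{lem}[Nepechiy \cite{Ne}]\label{nep}
  Near every $p\in X$ there is a Lipschitz $(-2)$-concave function $f$ with $f(x)=-|px|^2+o(|px|^2)$.
\end{lem}

For $p\in\partial X$, one applies this in the double of $X$ and takes the minimum of the function and its reflection.

\begin{lem}\label{critical}
  If $(\gamma,\mu)$ is critical and $\mu(\mathbb S)=\ell^2>0$, then $t\mapsto\gamma(t/\ell)$ is a closed quasigeodesic of length $\ell$.
\end{lem}

\begin{proof}
  Moves (I) for $\pm\xi$ give $\int\xi'd\mu=0$ for all $\xi$. Thus $\mu=\ell^2dt$, and $\gamma$ is $\ell$-Lipschitz. Moves (II) then give, in the sense of distributions,
  \begin{equation}\label{qg}
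    (f\circ\gamma)''\le\lambda\ell^2\qquad\text{for every $\lambda$-concave $f$.}
  \end{equation}
  It remains to show that the speed of $\gamma$ is exactly $\ell$. Fix $t_0$, and take $f$ from Lemma \ref{nep} at $p=\gamma(t_0)$. By (\ref{qg}), the function $u(t)=f(\gamma(t))+\ell^2(t-t_0)^2$ is concave near $t_0$. Since $u(t)=O((t-t_0)^2)$, we have $u(t_0)=u'(t_0)=0$, and so $u\le0$. This says that
  $$|p\,\gamma(t)|^2\ge\ell^2(t-t_0)^2-o((t-t_0)^2),$$
  as required.
\end{proof}

\begin{lem}\label{deform}
  Suppose that $E$ contains no closed quasigeodesic of length at most $\ell$. Then for every $\delta>0$ there is a homotopy $G_s\colon\cZ^{\ell^2}\to\cZ^{\ell^2}$, $0\le s\le1$, such that $G_0$ is the identity and $\cE\circ G_1\le\delta^2$.
\end{lem}

\begin{proof}
  By Lemma \ref{critical}, the compact set $K=\{\delta^2\le\cE\le\ell^2\}$ contains no critical pair. By (\ref{slope}), it is covered by open sets $U_1,\dots,U_m$ of $\cZ^{\ell^2}$ with the following property. On $U_i$ some move is defined for $0\le s\le s_i$ and satisfies $\cE(z_s)\le\cE(z)-c_is$, where $c_i,s_i>0$.

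  Choose continuous functions $\chi_i\colon\cZ^{\ell^2}\to[0,1]$ with $\supp\chi_i\subset U_i$ and $\sum\chi_i>0$ on $K$. Let $F_i$ apply the $i$-th move with parameter $s_i\chi_i(z)$, and let it be the identity outside $U_i$. Then $F=F_m\circ\dots\circ F_1$ is homotopic to the identity of $\cZ^{\ell^2}$ and does not increase $\cE$. For $z\in K$, the first $i$ with $\chi_i(z)>0$ gives a strict decrease. By compactness, $\cE\circ F\le\cE-c$ on $K$ for some $c>0$. A sufficiently high iterate of $F$ serves as $G_1$.
\end{proof}

\section{The depth of short loops}

In this section and the next, a \emph{path} is a $1$-Lipschitz map $a\colon[0,T]\to E$, and $|a|=T\ge0$ is its \emph{duration}. Paths converge if their durations converge and their extensions by constants converge uniformly. Denote the space of paths by $\cP$. Concatenation $ab$ and reversal $a^{-1}$ are continuous operations on it.

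Write $a\simeq_\ell b$ if $a$ and $b$ are joined by a continuous family of paths with fixed endpoints and durations at most $\ell$. For instance, $a\simeq_{|a|}\bar a$, where $\bar a$ is the arclength parametrization of $a$. The \emph{depth} of a loop $c$ is
$$\dep(c)=\inf\{\ell:c\simeq_\ell\text{ the loop of duration }0\}\in[\,|c|,\infty].$$
Put
$$S(\epsilon)=\sup\{\dep(c):|c|\le\epsilon\},$$
where all base points are allowed. This is a nondecreasing function with $S(\epsilon)\ge\epsilon$.

Suppose that $a$ and $b$ have the same endpoints and $|a|+|b|\le\epsilon$. We can deform $a$ to $ab^{-1}b$ and then contract $ab^{-1}$. Therefore
\begin{equation}\label{swap}
  a\simeq_\ell b\qquad\text{for every }\ell>S(\epsilon)+|b|.
\end{equation}
We begin with three elementary estimates.

\begin{lem}\label{elementary}
  Let $c$ be a loop.
  \begin{enumerate}
    \item Let $h$ be a push of the image of $c$, of duration $T\le D$, and let $\tilde c(t)=h_T(c(t/2))$, $0\le t\le2|c|$. Then
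    $$\dep(c)\le\dep(\tilde c)+2D,\qquad\dep(\tilde c)\le\dep(c)+|c|+2D.$$
    \item If the image of $c$ has $d_E$-diameter at most $R$, where $R>0$, then
    $$\dep(c)\le S(3R)+R+|c|.$$
    \item Let $c=a_1\cdots a_k$, and let $c'=a_1'\cdots a_k'$ be another loop. Suppose that $|a_i|,|a_i'|\le\rho$ for all $i$, and that corresponding vertices are at $d_E$-distance at most $\rho$. Then
    $$\dep(c)\le\max\{\dep(c'),S(4\rho)\}+|c|+|c'|+3\rho.$$
  \end{enumerate}
\end{lem}

\begin{proof}
  (1) First slow $c$ down by a factor of $2$. Then apply $h_t$, joining the moving base point to the original one along its trajectory. If $w$ is the whole trajectory, this gives $c\simeq_{2|c|+2D}w\tilde cw^{-1}$. Running $h$ backwards gives $\tilde c\simeq_{2|c|+2D}w^{-1}cw$. In each case, contract the middle loop and then retract the tail. The estimates follow since $\dep(\tilde c)\ge2|c|$ and $\dep(c)\ge|c|$.

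  (2) Write $c=a_1\cdots a_k$ with $|a_i|\le R$. Let $w_i$ be a shortest path in $E$ from the base point to the end of $a_i$, with $w_0$ and $w_k$ trivial. For $i=1,\dots,k$ in turn, use (\ref{swap}) to replace $w_{i-1}a_i$ by $w_i$.

  (3) Let $w_i$ be a shortest path in $E$ from the $i$-th vertex of $c$ to the $i$-th vertex of $c'$, with $w_0=w_k$. Deform $c$ to $w_0w_0^{-1}c$, and pass through the loops
  $$w_0\,a_1'\cdots a_i'\,w_i^{-1}\,a_{i+1}\cdots a_k,\qquad i=0,\dots,k,$$
  using (\ref{swap}) to replace $w_{i-1}^{-1}a_i$ by $a_i'w_i^{-1}$. Thus $c\simeq_\ell w_0c'w_0^{-1}$ for every $\ell>S(4\rho)+|c|+|c'|+3\rho$. Now contract $c'$ and retract the tail.
\end{proof}

Put $\Delta=2M_1D$. By Corollary \ref{intrinsic}(3), the $d_E$-diameter of $E$ is at most $\Delta$. Apply Theorem B to $X=\bar B(p,D)$, and fix the resulting balls $\bar B(x_\alpha,r_\alpha)$.

The next lemma says that a range of scales containing no radius $r_\alpha$ adds only a bounded amount to the depth, however wide the range is.

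\begin{lem}\label{gap}
  Let $0<\epsilon'\le\epsilon\le3\Delta$. If no $r_\alpha$ lies in $(\epsilon'/(6M_1),\,N\epsilon]$, then
  $$S(\epsilon)\le S(\epsilon')+C_1.$$
  If no $r_\alpha$ lies in $(0,N\epsilon]$, then $S(\epsilon)\le C_1$.
\end{lem}

\begin{proof}
  Let $|c|\le\epsilon$. Theorem B pushes $c$ to a loop $\tilde c$ in a ball of radius $r_\alpha\le N\epsilon$. In the first case, $r_\alpha\le\epsilon'/(6M_1)$. By Corollary \ref{intrinsic}(3), the image of $\tilde c$ then has $d_E$-diameter at most $\epsilon'/3$. Lemma \ref{elementary}(1) and (2) give
  $$\dep(c)\le S(\epsilon')+\epsilon'/3+2\epsilon+2D.$$
  In the second case $\tilde c$ is constant, so $\dep(c)\le2\epsilon+2D$. We may take $C_1=7\Delta+2D$.
\end{proof}

To cross the remaining scales, we use the absence of closed quasigeodesics.

\begin{lem}\label{double}
  Let $0<\epsilon\le3\Delta$. If $E$ contains no closed quasigeodesic of length at most $\epsilon$, then
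  $$S(\epsilon)\le S(\epsilon/2)+C_2.$$
\end{lem}

\begin{proof}
  Let $|c|\le\epsilon$, and let $\gamma$ be the linear reparametrization of $c$ on $\mathbb S$. Apply Lemma \ref{deform}, with $\ell=\epsilon$ and $\delta=\epsilon/2$, to the pair $(\gamma,\epsilon^2dt)$. Sampling the homotopy finely, we obtain closed curves $\gamma=\gamma_0,\gamma_1,\dots,\gamma_J$ such that
  $$\int|\gamma_j'|^2dt\le\epsilon^2,\qquad d_E(\gamma_j(t),\gamma_{j+1}(t))\le\epsilon/8\quad\text{for all }t,$$
  and $\gamma_J$ has length at most $\epsilon/2$. We have no bound on $J$.

  Let $c_j$ be the arclength parametrization of $\gamma_j$, based at $\gamma_j(0)$. Then $|c_j|\le\epsilon$. By the Cauchy--Schwarz inequality, the vertices $\gamma_j(i/256)$ divide $c_j$ into $256$ arcs of duration at most $\epsilon/16$. Put
  $$d_j=\max\{\dep(c_j),S(\epsilon/2)\}.$$
  Then $d_J=S(\epsilon/2)$, and Lemma \ref{elementary}(3) with $\rho=\epsilon/8$ gives
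  \begin{equation}\label{step}
    d_j\le d_{j+1}+3\epsilon.
  \end{equation}

  We now sort the loops $c_j$ into a bounded number of types. For each $\alpha$, fix a cover of $E\cap\bar B(x_\alpha,N\epsilon)$ by at most $M_{16N}$ closed $d_E$-balls of radius $\epsilon/16$. Theorem B pushes $c_j$ to a loop $\tilde c_j$ in some $E\cap\bar B(x_\alpha,N\epsilon)$. The \emph{type} of $j$ consists of this $\alpha$ and, for each of the $256$ vertices of $\tilde c_j$, a chosen member of the cover that contains it. There are at most $P=N\cdot M_{16N}^{256}$ types.

  Suppose that $j$ and $j'$ have the same type. The arcs of $\tilde c_j$ and $\tilde c_{j'}$ have duration at most $\epsilon/8$, and corresponding vertices are at $d_E$-distance at most $\epsilon/8$. By Lemma \ref{elementary}(3),
  $$\dep(\tilde c_j)\le\max\{\dep(\tilde c_{j'}),S(\epsilon/2)\}+5\epsilon.$$
  Combining this with Lemma \ref{elementary}(1), we get
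  \begin{equation}\label{jump}
    d_j\le d_{j'}+6\epsilon+4D.
  \end{equation}

  Start at $j=0$ and jump to the last index of the same type. If this index is not $J$, step to the next index and repeat. No type is used twice, so we reach $J$ after at most $P$ jumps and $P$ steps. By (\ref{step}) and (\ref{jump}),
  $$\dep(c)\le\epsilon+d_0\le S(\epsilon/2)+\epsilon+P(9\epsilon+4D).$$
  Since $\epsilon\le3\Delta$, the lemma follows.
\end{proof}

\begin{cor}\label{depth}
  If $E$ contains no closed quasigeodesic of length at most $3\Delta$, then $S(3\Delta)\le C_3$.
\end{cor}

\begin{proof}
  Put $\epsilon_j=2^{-j}\cdot3\Delta$. Call $j\ge0$ \emph{bad} if some $r_\alpha$ lies in $(\epsilon_{j+1}/(6M_1),\,N\epsilon_j]$, and \emph{good} otherwise. Each $r_\alpha$ makes at most $1+\log_2(12M_1N)$ indices bad. So the number of bad indices is at most some $b=b(n,D)$. The good indices form at most $b+1$ runs of consecutive integers, the last of which is infinite.

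  For a bad $j$, Lemma \ref{double} gives $S(\epsilon_j)\le S(\epsilon_{j+1})+C_2$. For a finite good run $j,\dots,j'-1$, Lemma \ref{gap} gives $S(\epsilon_j)\le S(\epsilon_{j'})+C_1$. If the infinite run starts at $j$, the same lemma gives $S(\epsilon_j)\le C_1$. Adding these, we obtain $S(3\Delta)\le bC_2+(b+1)C_1$.
\end{proof}

\section{Globalization to sweepouts}

We now pass from single loops to families. In the next two lemmas we assume $S(3\Delta)<\infty$ and put $H=S(3\Delta)+7$. Let $\cP_T\subset\cP$ be the space of paths of duration $T$, with free endpoints.

\begin{lem}\label{localshort}
  Every $a_0\in\cP_T$ has a neighborhood $U\subset\cP_T$ with a continuous map $\Theta\colon U\times[0,1]\to\cP$ such that $\Theta(a,s)$ has the same endpoints as $a$, and
  $$\Theta(a,0)=a,\qquad|\Theta(a,s)|\le T+H,\qquad|\Theta(a,1)|\le H.$$
\end{lem}

\begin{proof}
  Choose $0=t_0<\dots<t_m=T$ with $t_i-t_{i-1}\le1$, so that $a_0([t_{i-1},t_i])$ lies in an open ball $V_i$ which has a push of duration at most $1$ into a point. This is possible by Corollary \ref{local}.

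  Let $u$ be a path in $V_i$ with $|u|\le2$. As in Lemma \ref{elementary}(1), the push deforms $u$, with fixed endpoints and durations at most $6$, to the trajectory of its initial point followed by the reversed trajectory of its final point. Hence any two such paths with the same endpoints are joined by a homotopy with durations at most $6$, and this homotopy depends continuously on the two paths.

  For small $\delta>0$, let $U$ consist of the paths $a\in\cP_T$ with $a([t_{i-1},t_i])\subset V_i$ and $|a(t_i)\,a_0(t_i)|<\delta$ for all $i$. Let $w_i(a)$ be the trajectory from $a(t_i)$ to $a_0(t_i)$ under the push of $\bar B(a_0(t_i),\delta)$ into its center. It depends continuously on $a$. We take $\delta$ so small that these paths have duration at most $1$, and $w_{i-1}(a)$ and $w_i(a)$ lie in $V_i$.

  Deform $a$ to $w_0w_0^{-1}a$, and then pass through the paths
  $$w_0\cdot a_0|_{[0,t_i]}\cdot w_i^{-1}\cdot a|_{[t_i,T]},\qquad i=0,\dots,m.$$
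  At the $i$-th step, the homotopy described above replaces $w_{i-1}^{-1}\cdot a|_{[t_{i-1},t_i]}$ by $a_0|_{[t_{i-1},t_i]}\cdot w_i^{-1}$. This deforms $a$ to $w_0a_0w_m^{-1}$, continuously in $a$ and with durations at most $T+7$.

  Finally we shorten the fixed middle path $a_0$. While its duration exceeds $2\Delta$, use (\ref{swap}) to replace its initial arc of duration $2\Delta$ by a shortest path in $E$. Each replacement saves at least $\Delta$. The total duration stays below $T+2+S(3\Delta)$, and at the end it is at most $2\Delta+2\le H$.
\end{proof}

These local deformations need not agree where their domains overlap. We avoid the conflict by applying overlapping ones to different parts of a loop.

\begin{lem}\label{sweep}
  Every continuous family $F\colon S^k\to\cP$ of loops based at $p$ is homotopic, through such families, to a family of loops of duration at most $(k+1)(k+2)H$.
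\end{lem}

\begin{proof}
  Put $T=(k+2)H$ and $\ell=\max_u|F(u)|$, and suppose that $\ell>(k+1)T$. It suffices to lower $\ell$ by $H$. By appending constant paths, we may assume that all loops have duration $\ell$. For $j=0,\dots,k$, let $F_j(u)\in\cP_T$ be the restriction of $F(u)$ to $[jT,(j+1)T]$.

  Take a fine triangulation of $S^k$. Let $\mathcal V_j$ be the family of open stars, in the barycentric subdivision, of the barycenters of the $j$-simplices. The members of each $\mathcal V_j$ are pairwise disjoint, and the $k+1$ families together cover $S^k$. If the triangulation is fine enough, then $F_j$ maps each $V\in\mathcal V_j$ into a neighborhood from Lemma \ref{localshort}. Denote the corresponding deformation by $\Theta_V$. Choose continuous functions $\chi_j\colon S^k\to[0,1]$ with
  $$\supp\chi_j\subset\bigcup\mathcal V_j,\qquad\max_j\chi_j\equiv1.$$

  For every $j$ and $u\in V\in\mathcal V_j$, replace the arc $F_j(u)$ by $\Theta_V(F_j(u),s\chi_j(u))$, where $0\le s\le1$. This is a homotopy of $F$. At $s=1$ and for each $u$, one of the $k+1$ arcs has duration at most $H$, and each of the others has duration at most $T+H$. The new loop therefore has duration at most
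  $$\ell-(T-H)+kH=\ell-H.$$
\end{proof}

\begin{proof}[{\bf Proof of Theorem A}]
  If $\diam X<1$, rescale $X$ to have diameter $1$; this preserves the curvature bound. So we may assume $1\le\diam X\le D$. It is then enough to find a closed quasigeodesic in $E$ of length at most
  $$\ell=\max\{3\Delta,\ n(n+1)(C_3+7)\}.$$
  Suppose that there is none. By Corollary \ref{depth}, $H\le C_3+7$.

  The space $E$ is a connected noncontractible ANR of dimension at most $n$. By the theorems of Hurewicz and Whitehead, the least $m\ge1$ with $\pi_m(E)\ne0$ satisfies $m\le n$. By Corollary \ref{intrinsic}(4), there is a Lipschitz map $S^m\to E$ which is not null-homotopic.

  If $m=1$, Lemma \ref{sweep} deforms this loop to one of duration at most $\ell$. Lemma \ref{deform} then deforms it freely to an arbitrarily short loop. Such a loop is null-homotopic, a contradiction.

  Let $m\ge2$. Sweeping out $S^m$ by loops through one point, we obtain a continuous family $F\colon S^{m-1}\to\cP$ of loops based at some $p\in E$. After linear reparametrization, it represents a nonzero element of $\pi_{m-1}(\Omega_pE)$, where $\Omega_pE$ is the based loop space. Let $\Lambda E$ be the free loop space. The evaluation fibration $\Lambda E\to E$ has a section, so $\pi_{m-1}(\Omega_pE)\to\pi_{m-1}(\Lambda E)$ is injective. Hence $F$ is not null-homotopic in $\Lambda E$.

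  By Lemma \ref{sweep}, we may assume $|F(u)|\le\ell$ for all $u$. Let $\gamma_u$ be the linear reparametrization of $F(u)$ on $\mathbb S$. Then $u\mapsto(\gamma_u,\ell^2dt)$ is a continuous map into $\cZ^{\ell^2}$. By Lemma \ref{deform}, $F$ is homotopic in $\Lambda E$ to a family of arbitrarily short loops. By Corollary \ref{intrinsic}(4), it is then homotopic to a family of constant loops. As $\pi_{m-1}(E)=0$, that family is null-homotopic, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor.main}}]
  A compact $n$-dimensional Alexandrov space $Y$ has $H_n(Y;\mathbb Z_2)\ne0$ if and only if $\partial Y=\varnothing$ (see \cite{GP,Mi}). In case (1), $X$ is therefore not contractible, and Theorem A applies with $E=X$. For a manifold with $\sec\ge0$, rescale it to have diameter $1$ and take $D=1$.

  In case (2), $H_n(X;\mathbb Z_2)=0$, while the double of $X$ has nonzero $n$-th homology. The Mayer--Vietoris sequence gives $H_{n-1}(\partial X;\mathbb Z_2)\ne0$. Since $n\ge2$, some component $E$ of $\partial X$ is not contractible, and Theorem A applies to it.
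\end{proof}

\section{Examples}

\begin{example}
  A typical closed convex surface in $\mathbb R^3$, in the sense of Baire category, has no closed geodesic \cite{Gru}. So for singular spaces, quasigeodesics cannot be replaced by geodesics in Theorem A. Some hypothesis on $E$ is also needed, since a single vertex of a cube is an extremal subset of the solid cube.
\end{example}

\begin{example}
  Let $X$ be the product of circles of lengths $\delta_1\gg\dots\gg\delta_n$, and let $A$ be the $i$-th circle factor. Then $\diam A=\delta_i/2$. Any loop homotopic to $A$ projects onto the $i$-th factor, so it does not lie in a ball of radius less than $\delta_i/2$. Thus, when Theorem B is applied to all of $X$, its list must contain a radius in $[\delta_i/2,N\delta_i/2]$ for every $i$. The radii $r_\alpha$ record the scales at which $X$ collapses.
\end{example}

\begin{example}
  Let $E=X\in\Alex^2(1)$ be the spherical suspension of a circle of small length $\delta$. Every contraction of the equator must pass through a pole, which is at distance $\pi/2$ from the base point. Hence $S(\delta)\ge\pi$, however small $\delta$ is. So short loops need not have small depth, even in a simply connected space. This is why Section 3 counts the scales at which the depth can increase.
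\end{example}

\begin{thebibliography}{Pet16}

\bibitem[AKP]{AKP} S. Alexander, V. Kapovitch and A. Petrunin, \emph{An optimal lower curvature bound for convex hypersurfaces in Riemannian manifolds}, Illinois J. Math. 52 (2008), 1031--1033.

\bibitem[BGP]{BGP} Yu. Burago, M. Gromov and G. Perelman, \emph{A.\,D. Aleksandrov spaces with curvatures bounded below}, Russian Math. Surveys 47 (1992), no. 2, 1--58.

\bibitem[Cr]{Cr} C. Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. 27 (1988), 1--21.

\bibitem[Fu]{Fu} T. Fujioka, \emph{Uniform boundedness on extremal subsets in Alexandrov spaces}, arXiv:1809.00603.

\bibitem[Gr81]{Gr81} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem[Gr83]{Gr83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem[GP]{GP} K. Grove and P. Petersen, \emph{A radius sphere theorem}, Invent. Math. 112 (1993), 577--583.

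\bibitem[Gru]{Gru} P. Gruber, \emph{A typical convex surface contains no closed geodesic}, J. Reine Angew. Math. 416 (1991), 195--205.

\bibitem[KPT]{KPT} V. Kapovitch, A. Petrunin and W. Tuschmann, \emph{Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math. 171 (2010), 343--373.

\bibitem[Le]{Le} N. Lebedeva, \emph{The boundary conjecture for smoothable Alexandrov spaces}, arXiv:2611.30860.

\bibitem[LV]{LV} N. Lebedeva and P. Vorobyeva, \emph{Boundaries and deformations of polyhedral Alexandrov spaces}, arXiv:2611.41184.

\bibitem[Li]{Li} N. Li, \emph{Globalization with probabilistic convexity}, arXiv:1310.6815.

\bibitem[LF]{LF} L. Lyusternik and A. Fet, \emph{Variational problems on closed manifolds}, Dokl. Akad. Nauk SSSR 81 (1951), 17--18.

\bibitem[Mi]{Mi} A. Mitsuishi, \emph{Orientability and fundamental classes of Alexandrov spaces with applications}, arXiv:1610.08024.

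\bibitem[NR03]{NR03} A. Nabutovsky and R. Rotman, \emph{Upper bounds on the length of a shortest closed geodesic and quantitative Hurewicz theorem}, J. Eur. Math. Soc. 5 (2003), 203--244.

\bibitem[NR13]{NR13} A. Nabutovsky and R. Rotman, \emph{Length of geodesics and quantitative Morse theory on loop spaces}, Geom. Funct. Anal. 23 (2013), 367--414.

\bibitem[Ne]{Ne} A. Nepechiy, \emph{Toward canonical convex functions in Alexandrov spaces}, arXiv:1910.00253.

\bibitem[PP]{PP} G. Perelman and A. Petrunin, \emph{Extremal subsets in Aleksandrov spaces and the generalized Liberman theorem}, St. Petersburg Math. J. 5 (1994), 215--227.

\bibitem[Pet07]{Pet07} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. 11 (2007), 137--201; arXiv:1304.0292.

\bibitem[Pet16]{Pet16} A. Petrunin, \emph{A globalization for non-complete but geodesic spaces}, Math. Ann. 366 (2016), 387--393.

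\bibitem[Po]{Po} A. Pogorelov, \emph{Quasi-geodesic lines on a convex surface}, Mat. Sb. 25 (1949), 275--306.

\bibitem[Ro00]{Ro00} R. Rotman, \emph{Upper bounds on the length of the shortest closed geodesic on simply connected manifolds}, Math. Z. 233 (2000), 365--398.

\bibitem[Ro24]{Ro24} R. Rotman, \emph{Positive Ricci curvature and the length of a shortest periodic geodesic}, J. Geom. Anal. 34 (2024).

\bibitem[Tr]{Tr} A. Treibergs, \emph{Estimates of volume by the length of shortest closed geodesics on a convex hypersurface}, Invent. Math. 80 (1985), 481--488.

\bibitem[Ya]{Ya} T. Yamaguchi, \emph{Collapsing and essential coverings}, arXiv:1205.0441.

\end{thebibliography}

\end{document}
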